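# Rigid components of the nilpotent variety and the canonical basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** The irreducible components of Lusztig's nilpotent variety form a basis of the top degree part of the cohomological Hall algebra of a quiver. We prove that a component with a dense orbit occurs in the characteristic cycle of only one simple Lusztig sheaf. We deduce the open orbit conjecture of Geiss, Leclerc and Schröer for every symmetric Kac–Moody algebra. We compute the head and the socle of a product of two simple modules over a quiver Hecke algebra when one factor comes from such a component. In finite type, and more generally for quantum unipotent subgroups, we prove conversely that every real element of the dual canonical basis comes from a dense orbit. As a corollary, we obtain the irreducibility criteria conjectured by Lapid and Mínguez for parabolic induction on $p$-adic general linear groups.

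## 1. Introduction

In the early 90s, Lusztig attached to a quiver $Q$ without loops and a dimension vector $v$ a finite set of simple perverse sheaves on the space $E(v)$ of representations of $Q$, and a Lagrangian subvariety
$$\Lambda(v)\subset T^*E(v)$$
containing their singular supports [L91]. The sheaves give the canonical basis of the positive half of the quantum group of $Q$. The variety $\Lambda(v)$ consists of the nilpotent modules over the preprojective algebra $\Pi$.

Schiffmann and Vasserot studied in [SV17] the cohomological Hall algebra carried by the equivariant Borel–Moore homology of the varieties $\Lambda(v)$. Their conjecture comparing it with the Maulik–Okounkov Yangian is now a theorem [BD], [SV23], and explicit shuffle models are available, see e.g. [JN]. These results say little about the basis of fundamental classes of the irreducible components, which span the top degree part. The transition matrix between this basis and the canonical one is given by characteristic cycles. It is unitriangular, but it is not the identity [KSa], [H].

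The aim of this paper is to show that the geometry of $\Lambda(v)$ nevertheless controls the canonical basis at the components with a dense orbit, and that these components can be recognized from the multiplication.

We need some notation. For a component $Z$ of $\Lambda(v)$, let $P_Z$ be the corresponding simple perverse sheaf, $b_Z$ the element of the dual canonical basis $\mathbf B$, and $L_Z$ the simple module over the quiver Hecke algebra. We call $b_Z$ *real* if $b_Z^2\in q^{\mathbb Z}\mathbf B$. We call $Z$ *rigid* if it has a dense orbit or, equivalently, contains a module $x$ with $\operatorname{Ext}^1_\Pi(x,x)=0$. Let $\hom(X,Y)$ and $\operatorname{ext}(X,Y)$ be the generic dimensions of $\operatorname{Hom}_\Pi$ and $\operatorname{Ext}^1_\Pi$ on $X\times Y$.

*The open orbit conjecture.* In §4 we prove the following.

**Theorem A.** *Let $Q$ be any quiver without loops, and let $X$ be a rigid component.*

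(a) *The singular support of $P_Z$ contains $X$ only if $Z=X$.*

(b) *At $q=1$, the element $b_X$ is the dual semicanonical basis element attached to $X$.*

(c) *The element $b_X$ is real.*

Part (b) is the open orbit conjecture [GLS11, §18]. It says that the character of $L_X$ is given by the Euler characteristics of the varieties of composition series of a rigid module.

*Products.* If $X$ is rigid, let $X*Y$ be the closure of the set of extensions of a general module of $Y$ by a general module of $X$, the latter being the submodule. Define $Y*X$ similarly. Both are components. In §§4–5 we prove the following.

**Theorem B.** *Let $Q$ be any quiver without loops, and let $X,Y$ be components.*

(a) *The exponents of $q$ in the expansion of $b_Xb_Y$ in $\mathbf B$ lie between $\hom(X,Y)-\operatorname{ext}(X,Y)$ and $\hom(X,Y)$.*

*Assume further that $X$ is rigid.*

(b) *If $Y\subset SS(P_Z)$, then $\hom(X,Z)\leqslant\hom(X,Y)$ and $\hom(Z,X)\leqslant\hom(Y,X)$.*

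(c) *The module $L_X\circ L_Y$ is simple if and only if $\operatorname{ext}(X,Y)=0$. More precisely, the invariant $\mathfrak d(L_X,L_Y)$ of* [KKKO18] *equals $\operatorname{ext}(X,Y)$.*

(d) *Up to grading shifts, the head of $L_X\circ L_Y$ is $L_{X*Y}$ and its socle is $L_{Y*X}$.*

*Real elements.* For an element $w$ of the Weyl group, let $A(w)$ be the quantum unipotent subgroup. It is spanned by a subset of $\mathbf B$, which is all of $\mathbf B$ if $Q$ is of Dynkin type and $w$ is the longest element. In §6 we prove a converse to Theorem A(c).

**Theorem C.** *An element $b_Z$ of $A(w)$ is real if and only if $Z$ is rigid. In particular, this holds for all components if $Q$ is of Dynkin type.*

*Parabolic induction.* Let $F$ be a non-archimedean local field. The irreducible representations of the groups $GL_n(F)$ supported on a given cuspidal line are labelled by multisegments $\mathfrak m$, that is, by orbits of representations of a linearly oriented quiver of type $A$. Let $\pi_{\mathfrak m}$ be the representation, and $C_{\mathfrak m}$ the closure of the conormal bundle to the orbit. Parabolic induction has the same structure constants as $\mathbf B$ at $q=1$, with $\pi_{\mathfrak m}$ corresponding to $b_{C_{\mathfrak m}}$, see [LNT], [LM18]. So Theorems B and C give the following.

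**Corollary.** *The representation $\pi_{\mathfrak m}\times\pi_{\mathfrak m}$ is irreducible if and only if $C_{\mathfrak m}$ has a dense orbit. In that case, $\pi_{\mathfrak m}\times\pi_{\mathfrak n}$ is irreducible if and only if $\operatorname{ext}(C_{\mathfrak m},C_{\mathfrak n})=0$.*

*Comparison with earlier work.* Leclerc found the first non-real elements [Le]. The link between reality and rigidity was conjectured in [GS], [GLS05]. The Corollary and Theorem B(d) in type $A$ were conjectured by Lapid and Mínguez, who proved them for several families of multisegments [LM18], [LM20], [LM21]. The operation $*$ is due to Aizenbud and Lapid [AL].

To our knowledge, the most general known case of Theorem A(b) is that of the rigid modules reachable by mutations from a standard one. There it follows from the theorem of Kang, Kashiwara, Kim and Oh that cluster monomials belong to $\mathbf B$ [KKKO18], see also [Q]. For such modules $\mathfrak d$ is compared with $\operatorname{ext}$ in [Cao]. Our proof of Theorem A uses neither mutations nor $R$-matrices. Nakajima proposed in [N13] to approach this question through singular supports.

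The proof of Theorem C does use [KKKO18]. It also borrows the relation between mutations and wall-crossing from [Ke], [Nag], [Ef], [Bri]. We do not prove that every rigid module is reachable, and we do not treat the real elements lying outside all the $A(w)$.

*Plan of the paper.*

- §2 recalls some properties of vanishing cycles.
- In §3 we introduce $\Lambda(v)$ and the algebra $A$ spanned by $\mathbf B$, and we describe $\Lambda(v)$ near a module with a rigid summand.
- In §4 we express products of microlocal multiplicities as stalks of perverse sheaves, and deduce Theorems A and B(a).
- In §5 we finish the proof of Theorem B.
- In §6 we show that a real element determines a chamber in a space of stability conditions, and deduce Theorem C.

## 2. Vanishing cycles

Varieties and sheaves are over $\mathbb C$. For a complex $H$ of vector spaces, set $\dim_qH=\sum_k\dim H^k\,q^k$.

Let $P$ be a constructible complex on a vector space $E$. Its characteristic cycle $\sum_Zm_Z(P)[Z]$ is normalized to be effective if $P$ is perverse. For a polynomial $f$, let $\Gamma_f\subset T^*E$ be the graph of $df$. Let $\phi_f(P)_e$ be the stalk at $e$ of the vanishing cycles of $f-f(e)$, in the perverse normalization. We use the following facts.

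**(V1)** The functor $\phi_f$ preserves perversity and commutes with proper direct images. We have $\phi_f(P)_e=0$ unless $df(e)\in SS(P)$. See [KSc].

**(V2)** There are integers $i(Z,f,e)$, independent of $P$, such that
$$\chi(\phi_f(P)_e)=\sum_Z i(Z,f,e)\,m_Z(P).$$
We have $i(Z,f,e)=0$ if $df(e)\notin Z$. We have $i(Z,f,e)=1$ if $Z$ is smooth at $df(e)$ and transverse there to $\Gamma_f$. See [Sch].

**(V3)** Let $\mathbb G_m$ act linearly on $E=E^-\oplus E^0\oplus E^+$, decomposed by the sign of the weights. Let $\iota$ be the inclusion of $E^0\oplus E^+$ and $\kappa$ its projection to $E^0$. Set $\operatorname{Hyp}=\kappa_!\iota^*$. If $P$ is equivariant and $f$ is invariant, then
$$\operatorname{Hyp}\phi_f(P)\simeq\phi_{f|E^0}\operatorname{Hyp}(P).$$
See [N17, §5], [Ri].

Let $P$ be perverse with singular support in a Lagrangian variety $\Lambda$. Assume that $df(e)$ is a smooth point of $\Lambda$, lying on the component $Z$, and that $\Gamma_f$ is transverse to $\Lambda$ there. By (V1) and (V2),
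$$\dim_q\phi_f(P)_e=m_Z(P).\tag{2.1}$$

To find equivariant transverse functions we shall *stabilize*. This means replacing $E$ by $E\times U$ for a vector space $U$, and $P$ by $\tilde P=P\boxtimes\mathbb C_U[\dim U]$. Each component $Z$ is then replaced by its product $Z\times U$ with the zero section, with the same multiplicity.

## 3. The nilpotent variety

### 3.1. Quivers

Let $Q=(I,\Omega)$ have no loops. The objects below do not depend on the orientation, and we may take it acyclic. Let $\langle\,,\rangle$ be the Euler form and $(\,,)$ its symmetrization. The group $G(v)=\prod_iGL(v_i)$ acts on $E(v)$, and the variety $\Lambda(v)$ is of pure dimension $\dim E(v)=v\cdot v-\langle v,v\rangle$.

For $x\in\Lambda(v)$ and $y\in\Lambda(v')$ we have, by [CB],
$$\hom(x,y)+\hom(y,x)-\operatorname{ext}(x,y)=(v,v').\tag{3.1}$$
Thus the orbit of $x$ has codimension $\operatorname{ext}(x,x)/2$ in $\Lambda(v)$. In particular, a rigid module is a smooth point of $\Lambda(v)$.

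Let $x,y$ have underlying spaces $V,V'$. Let $\mathbb G_m$ act with weight $1$ on $V$ and weight $0$ on $V'$. Then
$$E(v+v')=E^-\oplus E^0\oplus E^+,\qquad E^0=E(v)\times E(v'),\qquad \dim E^-=v\cdot v'-\langle v,v'\rangle.\tag{3.2}$$
Let $C(x,y)$ be the space of elements $c$ of weight $1$ in $T^*E(v+v')$ such that $(x\oplus y)+c$ is a $\Pi$-module. It is the space of cocycles for the extensions with submodule $x$ and quotient $y$. Hence
$$\dim C(x,y)=v\cdot v'-\hom(y,x)+\operatorname{ext}(y,x)=v\cdot v'+\hom(x,y)-(v,v').\tag{3.3}$$

### 3.2. The algebra $A$

We refer to [L91], [L93]. For a word $\mathbf i$ of weight $v$, let $\tilde F_{\mathbf i}$ be the smooth variety of pairs formed by a point of $E(v)$ and a composition series of type $\mathbf i$. The first letter labels the smallest submodule. Let $\pi_{\mathbf i}:\tilde F_{\mathbf i}\to E(v)$ be the projection.

The simple Lusztig sheaves are the simple perverse summands, up to shift, of the complexes $\pi_{\mathbf i*}\mathbb C$. Their singular supports lie in $\Lambda(v)$. By [KSa], [H], they are labelled by the components in such a way that the matrix $(m_Y(P_Z))$ is unitriangular for some total order.

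Let $A=\bigoplus_vA_v$ be the graded dual of their Grothendieck group over $\mathbb Z[q^{\pm1}]$, where $q$ is the shift $[-1]$. Its basis $\mathbf B=\{b_P\}$ is dual to the simple sheaves, and $b_Z=b_{P_Z}$. The product is dual to the functor
$$\operatorname{Res}=\operatorname{Hyp}[-\langle v',v\rangle],\tag{3.4}$$
taken with respect to (3.2). This functor takes a simple Lusztig sheaf to a direct sum of shifts of external products of such sheaves. So the structure constants lie in $\mathbb N[q^{\pm1}]$.

For basis elements $b,b'$ of weights $v,v'$ we have
$$b'b=q^{(v,v')}\,\overline{bb'},\tag{3.5}$$
where the bar fixes $\mathbf B$ and inverts $q$. The transposes $\partial_i$ of the left multiplications by the Chevalley generators satisfy
$$\partial_i(aa')=\partial_i(a)a'+q^{(\alpha_i,|a|)}a\,\partial_i(a'),\tag{3.6}$$
where $|a|$ is the weight of $a$.

For each component $Z$ set
$$m_Z=\sum_Pm_Z(P)\,b_P.$$
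These elements form a second basis of $A$, and $m_Z-b_Z\in\mathbb N\mathbf B$.

The complexified specialization of $A$ at $q=1$ is the polynomial ring $\mathcal A=U(\mathfrak n)^*_{\rm gr}$. A module $x\in\Lambda(v)$ defines an element $\varphi_x\in\mathcal A$. Its value on the monomial $\mathbf i$ is $\chi(Fl_{\mathbf i}(x))$, where $Fl_{\mathbf i}(x)$ is the variety of composition series of $x$ of type $\mathbf i$. The dual semicanonical basis consists of the $\varphi_z$, for $z$ a general point of a component. We have $\varphi_x\varphi_y=\varphi_{x\oplus y}$. See [L00], [GLS05].

The ring $\mathcal A$ has the Poisson bracket $\{a,a'\}=\frac{aa'-a'a}{q-1}\big|_{q=1}$. We extend it to the fraction field.

**Lemma 3.1.** *Let $a,a'$ be nonzero elements of $\mathcal A$ of the same weight. If $c=a/a'$ is Poisson central, then $c$ is a constant.*

*Proof.* Expanding (3.6) to first order at $q=1$ gives
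$$\partial_i\{r,s\}=\{\partial_ir,s\}+\{r,\partial_is\}+(\alpha_i,|r|)\,r\,\partial_is-(\alpha_i,|s|)\,s\,\partial_ir.$$
This is an identity between biderivations, so it holds for homogeneous fractions. Take $s=c$ and $r=\partial_ic$, of weights $0$ and $-\alpha_i$. We get $0=-2r^2$. Thus $\partial_ic=0$ for all $i$.

Choose a composition $\partial_{\mathbf i}$ of the $\partial_i$ such that $\partial_{\mathbf i}a'$ is a nonzero constant. Then $c=\partial_{\mathbf i}a/\partial_{\mathbf i}a'$ is a constant. $\square$

### 3.3. Extensions by a rigid module

Fix a rigid module $x\in\Lambda(v)$. Let $X$ be the closure of its orbit, and set $h=\hom(x,x)=(v,v)/2$.

For a component $Y$ of $\Lambda(v')$, let $Y^\circ$ be the set of smooth points of $\Lambda(v')$ which lie on $Y$ and at which $\hom(x,-)$ and $\hom(-,x)$ take their generic values. We define $X*Y$ and $Y*X$ using the modules in $Y^\circ$. Part (a) of the next lemma is in [AL]. We need the local statements as well.

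**Lemma 3.2.** *Let $y\in Y^\circ$.*

(a) *The set $X*Y$ is a component, and the map $Y\mapsto X*Y$ is injective.*

(b) *The component $X*Y$ is smooth at $x\oplus y$. The weight $1$ part of its tangent space there is $C(x,y)$.*

(c) *A component $Z$ through $x\oplus y$ satisfies $\hom(X,Z)\leqslant h+\hom(X,Y)$, with equality if and only if $Z=X*Y$.*

(d) *Such a component satisfies $\operatorname{ext}(X,Z)\leqslant\max(\operatorname{ext}(X,Y)-1,0)$.*

*The dual statements hold for $Y*X$ and $\hom(-,X)$.*

*Proof.* Set $n=h+\hom(x,y)$. Let $\Lambda'\subset\Lambda(v+v')$ be the reduced locally closed subset where $\hom(x,-)=n$. It is closed in a neighbourhood of $x\oplus y$. The spaces $\operatorname{Hom}(x,z)$ form a vector bundle of rank $n$ over $\Lambda'$.

Let $\mathcal E$ be the variety of pairs formed by a module $z\in\Lambda(v+v')$ and an embedding $x\to z$ with cokernel in $Y^\circ$. Since $x$ is rigid, any such $z$ lies in $\Lambda'$. So $\mathcal E$ is open in the vector bundle above.

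On the other hand, $\mathcal E$ fibers over the homogeneous space of injective graded linear maps $V\to V\oplus V'$. The fiber is the vector bundle $C(x,-)$ over $Y^\circ$. Thus $\mathcal E$ is smooth and irreducible, and (3.3) gives
$$\dim\mathcal E=v\cdot(v+v')+\dim E(v')+\dim C(x,y)=\dim E(v+v')+n.$$
Therefore the image of $\mathcal E$ is a smooth irreducible open subset of $\Lambda'$ of dimension $\dim E(v+v')$. Its closure $X*Y$ is a component, which coincides with $\Lambda'$ near $x\oplus y$. By semicontinuity, this proves (c).

The component $Y$ is recovered from the cokernel of a general map from $x$ to a general point of $X*Y$. This proves (a).

The affine space $(x\oplus y)+C(x,y)$ lies in $X*Y$, and $C(x,y)$ is the weight $1$ part of the kernel of the differential of the moment map. This proves (b).

Finally, assume that $\operatorname{ext}(x,y)>0$. A non-split extension $0\to x\to z\to y\to0$ satisfies $\hom(z,x)<h+\hom(y,x)$. Hence, for every $Z$ through $x\oplus y$, either the inequality in (c) or its dual is strict. So (d) follows from (3.1). If $\operatorname{ext}(x,y)=0$, it follows from semicontinuity. $\square$

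## 4. Microlocal multiplicities

### 4.1. The product formula

**Proposition 4.1.** *Let $x\in X$ and $y\in Y$ be smooth points of $\Lambda(v)$ and $\Lambda(v')$. Let $c_P(q)$ be the coefficient of $b_P$ in $m_Xm_Y$.*

(a) *The exponents of $c_P(q)$ lie between $\hom(x,y)-\operatorname{ext}(x,y)$ and $\hom(x,y)$.*

(b) *If $c_P(q)\neq0$, then $x\oplus y\in SS(P)$.*

(c) *Assume that $x$ is rigid and $y\in Y^\circ$. At $q=-1$ we have*
$$m_Xm_Y=\pm m_{X*Y}+\sum_Zn_Zm_Z,\qquad n_Z\in\mathbb Z,$$
*where $Z$ runs over the other components through $x\oplus y$. The same holds for $m_Ym_X$ and $Y*X$.*

*Proof.* We use the decomposition (3.2). Set
$$d=\dim C(x,y)-\dim E^-=\hom(x,y)-\langle v',v\rangle.$$
Stabilize by a space $U=U^-\oplus U^+$ of weights $-1,1$ such that $\dim U^--\dim U^+=d$. Set $\tilde E^\pm=E^\pm\oplus U^\pm$. Then
$$\operatorname{Hyp}(\tilde P)=\operatorname{Hyp}(P)[d]=\operatorname{Res}(P)[\hom(x,y)].\tag{4.1}$$

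The weight $1$ part of the stabilized cotangent bundle is $\tilde E^+\oplus(\tilde E^-)^*$. Its subspace $C(x,y)\oplus U^+$ has dimension $\dim\tilde E^-$. Hence there is a bilinear form $\beta$ on $\tilde E^+\times\tilde E^-$ whose graph is a complement to this subspace.

Let $e\in E^0$ be the base point of $(x,y)$. Choose a polynomial $f_0$ on $E^0$ such that $\Gamma_{f_0}$ passes through $(x,y)$ and is transverse there to $\Lambda(v)\times\Lambda(v')$. Then $f=f_0+\beta$ is $\mathbb G_m$-invariant.

For $e^+\in\tilde E^+$, the covector $df(e+e^+)$ is the sum of $x\oplus y$ and the point of the graph of $\beta$ over $e^+$. It lies in $\Lambda(v+v')\times U$ only if $e^+=0$. By (V1), the restriction of $\phi_f(\tilde P)$ to $e+\tilde E^+$ is supported at $e$. So (V3) gives
$$\phi_{f_0}(\operatorname{Hyp}\tilde P)_e\simeq\phi_f(\tilde P)_e.$$
Now apply (2.1) to the summands of $\operatorname{Res}(P)$ and use (4.1). We obtain
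$$c_P(q)=q^{\hom(x,y)}\dim_q\phi_f(\tilde P)_e.\tag{4.2}$$

The stalks of a perverse sheaf lie in degrees $\leqslant0$. This gives the upper bound in (a). The lower bound follows from the upper bound for $m_Ym_X$, by (3.5) and (3.1). Part (b) follows from (4.2) and (V1).

For (c), by (4.2) and (V2), it is enough to check that $\Gamma_f$ is transverse to $(X*Y)\times U$ at $x\oplus y$. Both tangent spaces are graded Lagrangian subspaces. In weight $0$ they are transverse by the choice of $f_0$, because the fixed locus of $X*Y$ lies in $\Lambda(v)\times\Lambda(v')$. In weight $1$ they are complementary by Lemma 3.2(b) and the choice of $\beta$. Taking annihilators, they are complementary in weight $-1$. The case of $m_Ym_X$ is the same. $\square$

By positivity, each term of $b_Xb_Y$ occurs in $m_Xm_Y$. Taking $(x,y)$ general, we get Theorem B(a).

### 4.2. The case of a rigid component

Let $x,X,h$ be as in §3.3. We call a component $Y$ *orthogonal* if $\operatorname{ext}(X,Y)=0$. We call $b_P$ *orthogonal* if $SS(P)$ contains an orthogonal component.

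**Lemma 4.2.** *Let $Y$ be a component of $SS(P')$, and let $b_P$ occur in $m_X^k\,b_{P'}$. Then $SS(P)$ has a component $Z$ such that*
$$\hom(X,Z)\leqslant\hom(X,Y)+kh,\qquad\operatorname{ext}(X,Z)\leqslant\max(\operatorname{ext}(X,Y)-k,0).$$
*In particular, $b_P$ is orthogonal if $k\geqslant\operatorname{ext}(X,Y)$.*

*Proof.* By induction we may assume that $k=1$. By positivity, $b_P$ occurs in $m_Xm_Y$. By Proposition 4.1(b), some component of $SS(P)$ passes through $x\oplus y$, where $y\in Y^\circ$. Apply Lemma 3.2(c), (d). $\square$

**Theorem 4.3.** *We have $m_X=b_X$.*

*Proof.* Let $b$ be any basis element occurring in $m_X$. Let $b_P$ be orthogonal of weight $v'$, and choose an orthogonal component $Y\subset SS(P)$. By Proposition 4.1(a) and positivity,
$$b\,b_P\in q^{\hom(X,Y)}\,\mathbb N\mathbf B.$$
So (3.5) gives
$$b\,b_P=q^{\,2\hom(X,Y)-(v,v')}\,b_P\,b.\tag{4.3}$$

The exponent does not depend on $b$, so the same relation holds with $m_X$ in place of $b$. Therefore, at $q=1$, the fraction $c=b/m_X$ Poisson commutes with every orthogonal basis element.

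By Lemma 4.2, for every $a\in\mathcal A$ the element $m_X^ka$ is a combination of orthogonal basis elements when $k$ is large. So is $m_X$ itself, because $X$ is orthogonal. Hence $c$ is Poisson central. By Lemma 3.1 it is a constant.

Thus only one basis element occurs in $m_X$. By unitriangularity, $m_X=b_X$. $\square$

This proves Theorem A(a).

### 4.3. Comparison with the semicanonical basis

**Proposition 4.4.** *At $q=1$ we have $b_X=\varphi_x$.*

*Proof.* Write $x=(u,\xi)\in E(v)\times E(v)^*$.

*Step 1: we construct a homogeneous test function.* The component $X$ is conic, so its open orbit is conic. Consider the group of pairs $(g,t)\in G(v)\times\mathbb G_m$ such that $gu=u$ and $\xi\circ g=t\xi$. It is an extension of $\mathbb G_m$ by the connected group $\operatorname{Aut}(x)$, so it splits, as one sees on a maximal torus. We get a cocharacter $\sigma$ of $G(v)$ which fixes $u$ and satisfies $\xi\circ\sigma(t)=t\xi$.

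Compose the action of $\sigma(t)$ on $T^*E(v)$ with the dilation by $t$ of the fibers. This action fixes $x$, preserves $\Lambda(v)$, and scales the symplectic form by $t$. So the tangent space at $x$ is graded, $T=\bigoplus_kT_k$, and $T_k$ is dual to $T_{1-k}$. The tangent spaces $T',T''$ of $\Lambda(v)$ and of the cotangent fiber are graded Lagrangian subspaces.

Stabilizing by a line of weight $k$ increases $\dim T'_k$ and $\dim T''_{1-k}$ by one. After stabilizing by a suitable $U$, we may therefore assume that $\dim T'_k=\dim T''_k$ for all $k\geqslant1$. For each such $k$ choose a common complement to $T'_k$ and $T''_k$, and take its annihilator in $T_{1-k}$. The sum of these spaces is a graded Lagrangian subspace transverse to $T'$ and $T''$.

This subspace is the graph of the differential of a quadratic form. Adding $\xi$, we get a polynomial $f$ on $E(v)\times U$ which is homogeneous of weight $1$, and such that $\Gamma_f$ is transverse to $\Lambda(v)\times U$ at $x$.

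*Step 2: we compute Euler characteristics.* Let $f_{\mathbf i}$ be the pullback of $f$ to $\tilde F_{\mathbf i}\times U$. At a point $(u,F)$, the image of $d\pi_{\mathbf i}$ is the sum of the tangent space to the orbit of $u$ and the space of representations preserving $F$. The covector $\xi$ kills the first space by the moment map equation. It kills the second one if and only if it preserves $F$. So the critical points of $f_{\mathbf i}$ over $(u,0)$ form the variety $Fl_{\mathbf i}(x)$.

At a critical point fixed by $\mathbb G_m$, the circle action trivializes the Milnor fibration, because $f_{\mathbf i}$ has weight $1$. By A'Campo's theorem [A], the Lefschetz number of the monodromy at a critical point is zero. Hence the Milnor fiber has Euler characteristic $0$, and the stalk of $\phi_{f_{\mathbf i}}(\mathbb C)$ has Euler characteristic $1$.

The Euler integral of a $\mathbb G_m$-invariant constructible function equals its integral over the fixed locus. Thus (V1) gives
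$$\chi\big(\phi_f(\pi_{\mathbf i*}\mathbb C\boxtimes\mathbb C_U)_{(u,0)}\big)=\chi(Fl_{\mathbf i}(x)).$$
Let $n_{\mathbf i,k}$ be the multiplicity of $P_X[-k]$ in $\pi_{\mathbf i*}\mathbb C$. By (2.1) and Theorem 4.3, we deduce that
$$\chi(Fl_{\mathbf i}(x))=(-1)^{\dim U}\sum_k(-1)^kn_{\mathbf i,k}.$$

*Step 3: we determine the signs.* The equivariant Ext groups between the complexes $\pi_{\mathbf i*}\mathbb C$ vanish in odd degrees [VV]. So all the $k$ with $n_{\mathbf i,k}\ne0$ have the same parity, independently of $\mathbf i$. Hence $\varphi_x=\pm b_X$.

Filter $x$ by taking, at each step, a whole isotypic part of the socle of the quotient. This is the only filtration of its type, so $\varphi_x$ takes the value $1$ on the corresponding monomial in divided powers. Since $b_X$ is nonnegative on such monomials, the sign is $+$. $\square$

This proves Theorem A(b). The module $x\oplus x$ is rigid and $\varphi_x^2=\varphi_{x\oplus x}$, so Theorem A(c) follows by positivity. From now on we also write $b_x$ for $b_X$.

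## 5. Products with a rigid factor

### 5.1. Quiver Hecke algebras

By [VV], [Ro], the algebra $A$ is the Grothendieck ring of the finite dimensional graded modules over the quiver Hecke algebras of $Q$ in characteristic zero. The $b_Z$ are the classes of the self-dual simple modules $L_Z$. The variable $q$ of [KKKO18] is our $q^{-1}$. We ignore grading shifts in statements about modules.

Let $\lambda(L,L')$ be the degree of the $R$-matrix, written $\Lambda(L,L')$ in [KKKO18], and set
$$2\,\mathfrak d(L,L')=\lambda(L,L')+\lambda(L',L)\geqslant0.$$
Let $L$ be real and let $L'$ be simple. The following is proved in [KKKO15] and [KKKO18, §§3.2, 4.1].

**(K1)** The module $L\circ L'$ has a simple head $L\nabla L'$ and a simple socle $L'\nabla L$. Each has multiplicity one, and each determines $L'$ when $L$ is given.

**(K2)** Let $S$ be a composition factor of $L\circ L'$. Then $\lambda(L,S)\leqslant\lambda(L,L')$, with equality if and only if $S=L\nabla L'$. Similarly $\lambda(S,L)\leqslant\lambda(L',L)$, with equality if and only if $S=L'\nabla L$.

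**(K3)** The module $L\circ L'$ is simple if and only if $\mathfrak d(L,L')=0$, if and only if $[L]$ and $[L']$ commute up to a power of $q$. In that case $[L][L']=q^{\lambda(L,L')}[L'][L]$.

If $L\circ L'$ is not simple, these facts imply that $\mathfrak d(L,S)<\mathfrak d(L,L')$ for every composition factor $S$. By induction we get the following.

**(K4)** For $k$ large, the classes of all the composition factors $S$ of $L^{\circ k}\circ L'$ commute with $[L]$ up to a power of $q$. The maximum of $\lambda(L,S)$ is $\lambda(L,L')$ and the minimum is $-\lambda(L',L)$. Each is attained by exactly one factor, counted with multiplicity.

### 5.2. The filtration by $\hom$

Keep the notation of §4.2, and write $b_Z=\sum_Yc_{Y,Z}\,m_Y$. The integer matrix $(c_{Y,Z})$ is unitriangular.

**Proposition 5.1.** *Let $Z$ be a component of $\Lambda(v')$.*

(a) *If $c_{Y,Z}\ne0$, then $\hom(X,Y)\leqslant\hom(X,Z)$.*

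(b) *We have $\lambda(L_X,L_Z)=2\hom(X,Z)-(v,v')$.*

*The same holds for $\hom(-,X)$ and $\lambda(L_Z,L_X)$.*

*Proof.* Let $b_P$ be orthogonal. By Proposition 4.1(a), there is an integer $n(P)$ such that $b_Xb_P\in q^{n(P)}\mathbb N\mathbf B$. The same proposition gives
$$n(P)\leqslant\hom(X,Y)\quad\text{for every component }Y\subset SS(P),\tag{5.1}$$
with equality if $Y$ is orthogonal. In particular, two orthogonal components with different values of $\hom(X,-)$ give elements $m_Y$ with disjoint supports in $\mathbf B$.

Let $n$ be the maximum of $\hom(X,Y)$ over the $Y$ with $c_{Y,Z}\ne0$. Then $n\geqslant\hom(X,Z)$. Take $k$ large and set $q=-1$. By Proposition 4.1(c) and Lemma 3.2, the element $b_X^kb_Z$ is a combination of elements $m_{Y'}$ with $Y'$ orthogonal and $\hom(X,Y')\leqslant n+kh$. The part where equality holds is
$$\sum_{\hom(X,Y)=n}\pm\,c_{Y,Z}\;m_{X*(X*\cdots(X*Y))}.$$
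This is nonzero by Lemma 3.2(a). So some $b_P$ with $n(P)=n+kh$ occurs in $b_X^kb_Z$.

On the other hand, Lemma 4.2 and (5.1) show that every $b_P$ occurring in $b_X^kb_Z$ is orthogonal and satisfies $n(P)\leqslant\hom(X,Z)+kh$. Hence $n=\hom(X,Z)$, which proves (a).

By (4.3) and (K3), the simple module $S$ of class $b_P$ satisfies
$$\lambda(L_X,S)=2n(P)-(v,v'+kv).$$
Since $(v,v)=2h$, part (b) follows from (K4). The dual statements are proved by multiplying on the right. $\square$

### 5.3. Proof of Theorem B

By Proposition 5.1(a) and unitriangularity, the families $\{b_Z\}$ and $\{m_Z\}$ with $\hom(X,Z)\leqslant n$ have the same span $A_{\leqslant n}$. This and the dual statement prove part (b).

By Proposition 5.1(b), its dual and (3.1), we have $\mathfrak d(L_X,L_Y)=\operatorname{ext}(X,Y)$. So part (c) follows from (K3).

For part (d), let $Z$ be a component of $\Lambda(v')$ and set $n=\hom(X,Z)$. Write $L_X\nabla L_Z=L_{Z'}$. By (K2) and Proposition 5.1(b), we have $\hom(X,Z')=n+h$, and all the other terms of $b_Xb_Z$ lie in $A_{\leqslant n+h-1}$. So, at $q=-1$, Proposition 4.1(c) gives
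$$b_{Z'}\equiv\sum_{\hom(X,Y)=n}\pm\,c_{Y,Z}\,m_{X*Y}\pmod{A_{\leqslant n+h-1}}.$$

The element $m_{Z'}$ occurs on the left. Hence $Z'=X*\tau(Z)$ for a component $\tau(Z)$ with $c_{\tau(Z),Z}\neq0$. By (K1) the map $\tau$ is injective, so it is a permutation of the finite set of components of $\Lambda(v')$. Since $(c_{Y,Z})$ is triangular, $\tau$ is the identity. The socle is treated in the same way. $\square$

## 6. Real elements

### 6.1. The cluster structure

Fix a reduced expression of $w$, of length $r$. Let $\mathcal C_w$ be the Frobenius category of $\Pi$-modules attached to $w$ in [BIRSc], [GLS11]. Let $R=R_1\oplus\cdots\oplus R_r$ be its standard cluster-tilting object, where $R_{n+1},\dots,R_r$ are the projective-injective summands.

Let $J$ be the stable endomorphism algebra of $R$. Let $\Gamma$ be its quiver, oriented so that the $J$-modules $\operatorname{Ext}^1(R,x)$ are representations of $\Gamma$. We extend scalars to $\mathbb Q(q^{1/4})$, and write $\doteq$ for equality up to a power of $q^{1/4}$. We use the following known results.

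**(C1)** The algebra $J$ is the Jacobian algebra of a potential $W$ on $\Gamma$. The arrows can be given degrees $0$ or $1$ so that $W$ has degree $1$ and every oriented cycle has positive degree [BIRSm], [ART]. In particular, no completion is needed. The quivers of the cluster-tilting objects of $\mathcal C_w$ have no loops [BIRSc].

**(C2)** The algebra $A(w)$ is spanned by a subset of $\mathbf B$, and is a quantum cluster algebra with initial cluster $b_{R_1},\dots,b_{R_r}$ [Ki], [GLS13]. Up to powers of $q$, its cluster monomials belong to $\mathbf B$ [KKKO18], and so does the product of a frozen variable with an element of $\mathbf B\cap A(w)$ [Ki].

The initial quantum torus has a basis $M^g$, $g\in\mathbb Z^r$, with
$$M^gM^{g'}=q^{\lambda(g,g')/2}M^{g+g'},\qquad M^{e_i}\doteq b_{R_i}.$$
Set $\theta_g=-(g_1,\dots,g_n)$. Define $p:\mathbb Z^n\to\mathbb Z^r$ by $p(e_k)=\sum_{j\to k}e_j-\sum_{k\to j}e_j$, where the sums include the frozen vertices. Set $y^\gamma=M^{p\gamma}$. The compatibility condition of the quantum seed says that, for $t=q$ or $t=q^{-1}$,
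$$y^\gamma M^g=t^{\theta_g\cdot\gamma}M^{g+p\gamma}=t^{2\theta_g\cdot\gamma}M^gy^\gamma,\qquad y^\gamma y^\delta=t^{\langle\gamma,\delta\rangle_\Gamma-\langle\delta,\gamma\rangle_\Gamma}y^{\gamma+\delta}.\tag{6.1}$$

A *series* means a formal sum $1+\sum c_\gamma y^\gamma$ over $\gamma\in\mathbb N^n\setminus\{0\}$. Its *support* is the set of these $\gamma$ with $c_\gamma\neq0$. An element is *pointed at $g$* if it is $\doteq M^gF$ for a series $F$.

**(C3)** Each element of $\mathbf B\cap A(w)$ is pointed at some $g$, and is determined by $g$ [KK].

**(C4)** For $x\in\mathcal C_w$ rigid, the Laurent expansion of $\varphi_x$ is pointed at a vector $g$ such that $\theta_g$ is the class of the two-term presilting complex over $J$ attached to $x$ [FK], [GLS12]. Every two-term presilting complex arises in this way [AIR]. By Theorem A, the element $b_x$ lies in $A(w)$ and is pointed at the same $g$.

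A representation is *$\theta$-semistable* if $\theta$ vanishes on its dimension vector and is nonnegative on those of its quotients. The classes of the summands of a two-term silting complex form a basis of $\mathbb Z^n$. We call the open cone which they span a *chamber*.

**(C5)** The chambers are the connected components of the interior of the set of $\theta\in\mathbb R^n$ for which there is no nonzero $\theta$-semistable $J$-module [As].

**(C6)** A finite sequence of mutations leads from the initial chamber $\mathbb R^n_{<0}$ to the chamber $\mathbb R^n_{>0}$ [GLS11, §13]. We call the corresponding cluster the *final* one.

### 6.2. Wall-crossing

For a variety $N$, let $[N]$ be its virtual Poincaré polynomial, with $[\mathbb A^1]=t^2$. If $\mathbb G_m$ acts on $N$ and $f$ is a function of weight $1$, set, as in [BBS],
$$[N,f]=[f^{-1}(0)]-[f^{-1}(1)].$$
Since $f$ is a trivial fibration away from $0$, we have $[N\times N',f+f']=[N,f]\,[N',f']$.

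Using the grading in (C1), define the series
$$\mathbb E=\sum_\gamma t^{\langle\gamma,\gamma\rangle_\Gamma}\,\frac{[\operatorname{Rep}(\Gamma,\gamma),\operatorname{tr}W]}{[G(\gamma)]}\;y^\gamma.$$
For $\theta\in\mathbb Q^n$, it has a unique factorization
$$\mathbb E=\mathbb E^\theta_+\,\mathbb E^\theta_0\,\mathbb E^\theta_-$$
into series supported where $\theta$ is positive, zero and negative. By the Harder–Narasimhan stratification and (6.1), the series $\mathbb E_0^\theta$ is given by the same formula as $\mathbb E$, restricted to the $\theta$-semistable representations.

Fix $d$. If $\theta'$ is close enough to $\theta$, then, modulo the terms of degree $>d$, the factorization for $\theta'$ is obtained by factorizing $\mathbb E^\theta_0$ further. This follows from uniqueness.

The next lemma shows that the contributions of semistable modules never cancel.

**Lemma 6.1.** *Let $\theta\in\mathbb Q^n$.*

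(a) *We have $\mathbb E_0^\theta=1$ if and only if there is no nonzero $\theta$-semistable $J$-module.*

(b) *Assume that the $\theta$-semistable $J$-modules are the sums of copies of one stable module $S$, of dimension $\gamma$. If $\theta_g\cdot\gamma=1$, then $\operatorname{Ad}(\mathbb E^\theta_0)M^g=M^g+M^{g+p\gamma}$.*

*Proof.* Let $a\in\mathbb Z^n_{>0}$. Let $N_{a,\delta}$ be the moduli space of $\theta$-semistable representations of $\Gamma$ of dimension $\delta$ with a graded linear map from $\mathbb C^a$ whose image lies in no proper $\theta$-semistable subrepresentation. By [ER], it is smooth of dimension $a\cdot\delta-\langle\delta,\delta\rangle_\Gamma$, and projective over the affine quotient.

Stratify all framed semistable representations by the smallest semistable subrepresentation containing the image of the framing. This gives
$$\mathbb E^\theta_0(t^{2a}y)=\Big(\sum_\delta t^{\langle\delta,\delta\rangle_\Gamma}[N_{a,\delta},\operatorname{tr}W]\,y^\delta\Big)\,\mathbb E^\theta_0(y).\tag{6.2}$$
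For any one $a$, the series in parentheses determines $\mathbb E_0^\theta$.

By (C1), the group $\mathbb G_m$ contracts the affine quotient to a point. So $N_{a,\delta}$ is the union of the attracting affine bundles over its fixed components $F$. Let $n_F$ be their ranks. The function $\operatorname{tr}W$ has weight $1$, so it is linear on each fiber. It vanishes on a fiber if and only if the fixed point is critical. Hence
$$[N_{a,\delta},\operatorname{tr}W]=\sum_Ft^{2n_F}\,[F\cap\operatorname{Crit}].\tag{6.3}$$

The critical locus consists of the framed $J$-modules. If it is nonempty, it contains a fixed point. Then (6.3) is nonzero, because its nonzero terms have positive leading coefficients. Taking $a$ large, we get (a).

In case (b), only the vectors $\delta=k\gamma$ contribute. Semistability is preserved by extensions, so $\operatorname{Ext}_J^1(S,S)=0$. The critical scheme is therefore the smooth Grassmannian $Gr(k,a\cdot\gamma)$, of codimension $k^2-\langle\delta,\delta\rangle_\Gamma$. The Hessian is nondegenerate on the normal bundle and pairs the weights $j$ and $1-j$. So exactly half of the normal weights are positive.

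By (6.3), the coefficient of $y^{k\gamma}$ in the parentheses of (6.2) is $t^{k^2}[Gr(k,a\cdot\gamma)]$. This is the same as for the quiver with one vertex and no arrow. So $\mathbb E_0^\theta$ is the series of that quiver, evaluated at $y^\gamma$. Formula (6.2) for that quiver, with a framing of dimension one, and (6.1) now give $\operatorname{Ad}(\mathbb E^\theta_0)M^g=M^g(1+ty^\gamma)$. $\square$

The following is the usual description of quantum mutations by conjugations, compare [Ke], [Ef].

**Lemma 6.2.** *Let $g_1,\dots,g_r$ be the vectors at which the final cluster variables are pointed. These variables are the elements $\operatorname{Ad}(\mathbb E)M^{g_i}$.*

*Proof.* By Lemma 6.1(a) and (C5), the series $\mathbb E_+^\theta$ is constant on each chamber. Attach to each cluster the family $\operatorname{Ad}(\mathbb E_+^\theta)M^{g_i}$, where $\theta$ lies in its chamber and the $g_i$ are its $g$-vectors. For the initial cluster we have $\mathbb E^\theta_+=1$, and for the final one $\mathbb E^\theta_+=\mathbb E$. By (C6), it is enough to check that adjacent families satisfy the quantum exchange relation.

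Let $g_k$ and $g'_k$ be exchanged, and let $\theta$ lie in the relative interior of the common facet. By [BST], [Ja], the $\theta$-semistable modules form the module category of a quotient of the stable endomorphism algebra of one of the two cluster-tilting objects, namely the quotient by the common summands. There are no loops, so this quotient is $\mathbb C$. Thus Lemma 6.1(b) applies, with $\gamma$ the positive $c$-vector of the mutation.

Name the two clusters so that $\theta_{g'_k}\cdot\gamma=1$. In passing from the first chamber to the second, $\mathbb E_+$ is multiplied on the right by $\mathbb E_0^\theta$. This factor commutes with $M^{g_i}$ for $i\ne k$, and takes $M^{g'_k}$ to $M^{g'_k}+M^{g'_k+p\gamma}$. The two exchange monomials have $g$-vectors $g_k+g'_k$ and $g_k+g'_k+p\gamma$, see [FZ, §6]. So this is the quantum exchange relation. $\square$

### 6.3. The expansion of a real element

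**Proposition 6.3.** *Let $b\in\mathbf B\cap A(w)$ be real and pointed at $g$. Then $b\doteq\operatorname{Ad}(\mathbb E_+^{\theta_g})M^g$.*

*Proof.* Set $\theta=\theta_g$, and let $L$ be the simple module of class $b$. By the Laurent phenomenon for the initial and final clusters and Lemma 6.2, there are series $F,F'$ with finite supports such that
$$b\doteq M^gF=\operatorname{Ad}(\mathbb E)(M^gF').\tag{6.4}$$
We claim that $\theta$ is positive on the support of $F$ and negative on that of $F'$.

Consider one of the two clusters. Let $C^a$ be the real simple module whose class is its cluster monomial pointed at $a$. By (K3), we have $\lambda(C^a,C^{a'})=\lambda(a,a')$.

Assume that all the exponents of the cluster monomial $C^a$ are large. By (6.4), the composition factors of $L\circ C^a$ are $C^{g+a}$ and the $C^{g+p\gamma+a}$, for $\gamma$ in the relevant support. By (6.1), the number $\lambda(p\gamma,a)$ is a fixed nonzero multiple of $\theta_a\cdot\gamma$. The latter is negative for the initial cluster and positive for the final one. So it is enough to prove that $\lambda(p\gamma,g)$ and $\lambda(p\gamma,a)$ have strictly opposite signs.

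Suppose that $\lambda(p\gamma,a)<0$. Then $\lambda(S,C^a)$ is maximal, among the composition factors $S$, at $S=C^{g+a}$. By (K2) for the real module $C^a$, we get
$$L\nabla C^a=C^{g+a},\qquad\lambda(L,C^a)=\lambda(g,a)$$
whenever the exponents are large. Now (K2) for the real module $L$ gives
$$\lambda(g,g+p\gamma+a)=\lambda(L,C^{g+p\gamma+a})<\lambda(L,C^a)=\lambda(g,a).$$
Thus $\lambda(p\gamma,g)>0$. If $\lambda(p\gamma,a)>0$, the same argument with the socle gives $\lambda(p\gamma,g)<0$. The claim is proved.

By (6.4) we have
$$\operatorname{Ad}(\mathbb E^\theta_+)^{-1}(M^gF)=\operatorname{Ad}(\mathbb E_0^\theta\,\mathbb E^\theta_-)(M^gF').$$
The left hand side is $M^g$ times a series supported where $\theta>0$. The right hand side is $M^g$ times a series supported where $\theta\leqslant0$. So both sides equal $M^g$. $\square$

### 6.4. Proof of Theorem C

One implication is Theorem A(c). Conversely, let $b=b_Z\in A(w)$ be real and pointed at $g$. Set $\theta=\theta_g$ and $\Phi=\operatorname{Ad}(\mathbb E_+^\theta)$, so that $b\doteq\Phi(M^g)$.

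*Step 1: we construct a cone of real elements.* Let $a\in\mathbb N^r$. We have
$$b^kM^a\doteq\Phi(M^{kg+a}F)$$
for a series $F$ supported where $\theta>0$. Decompose this element into eigenvectors for the conjugation by $b$. By (6.1), the component $\Phi(M^{kg+a})$ corresponds to the largest or the smallest exponent of $q$ in the eigenvalue. By (K4), for $k$ large it belongs to $\mathbf B$ up to a power of $q$.

Choose one $k$ which works for $a=e_1,\dots,e_r$. Let $H$ be the monoid generated by $g$ and the vectors $kg+e_i$. For $g'\in H$, the element $\Phi(M^{g'})$ is a product of basis elements. It becomes a single basis element after multiplication by a large power of $b$. By positivity it is itself a single basis element, up to a power of $q$. Since $2g'\in H$, it is real.

*Step 2: we show that this cone meets no wall.* Let $K\subset\mathbb R^n$ be the cone spanned by the $\theta_{g'}$, $g'\in H$. It has nonempty interior and contains $\theta$. By Step 1 and Proposition 6.3,
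$$\operatorname{Ad}(\mathbb E_+^{\theta_{g'}})M^{g'}=\Phi(M^{g'}),\qquad g'\in H.$$
By (6.1), the series $(\mathbb E_+^\theta)^{-1}\mathbb E_+^\eta$ is therefore supported on $\eta^\perp$ for every rational $\eta\in K$.

Let $\eta$ be a rational interior point of $K$, and fix $d$. For a small rational $\varepsilon>0$, the points $\eta^\pm=\eta\pm\varepsilon(1,\dots,1)$ lie in $K$ and are orthogonal to no nonzero dimension vector of degree $\leqslant d$. Hence, modulo the terms of degree $>d$,
$$\mathbb E_+^\eta\equiv\mathbb E_+^{\eta^-}\equiv\mathbb E_+^\theta\equiv\mathbb E_+^{\eta^+}\equiv\mathbb E_+^\eta\,\mathbb E_0^\eta.$$
Since $d$ is arbitrary, $\mathbb E_0^\eta=1$. By Lemma 6.1(a), there is no nonzero $\eta$-semistable $J$-module.

The parameters for which a given module is semistable form a rational polyhedral cone. So the same conclusion holds at every interior point of $K$. By (C5), the interior of $K$ lies in a chamber.

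*Step 3: we identify $Z$.* The integral vector $\theta$ lies in the closure of a chamber, so it is the class of a two-term presilting complex. By (C4), there is a rigid $x\in\mathcal C_w$ such that $b_x$ is pointed at a vector which differs from $g$ only in the frozen coordinates. By (C2) and (C3), there are projective-injective objects $R',R''$ of $\mathcal C_w$ such that
$$b_{R'}\,b_Z\doteq b_{x\oplus R''}.$$

By Theorem B(c), a general point $z$ of $Z$ satisfies $\operatorname{ext}(R',z)=0$. By Theorem B(d), the modules isomorphic to $R'\oplus z$, for $z$ general, are dense in the rigid component containing $x\oplus R''$. Hence one of them is rigid, and so is its summand $z$. Thus $Z$ is rigid. $\square$
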